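\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\M{\mathcal M}
\def\p{\partial}
\def\e{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Inverse problem on rotating black holes]{Ergoregions, continuation of Green's functions, and the inverse problem for waves on rotating black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study an inverse problem for the linear wave equation on stationary spacetimes having an ergoregion. The model case is the exterior of a rotating black hole, where no single Killing field is timelike everywhere but some Killing field is timelike at each point. We prove that waves produced and observed in an arbitrarily thin tube around one stationary observer determine such a spacetime up to isometry, the ergoregion included. The metric is only assumed to be smooth, and no condition on trapping is imposed. We also show that, in three space dimensions, the metric in the ergoregion is not determined if the axial symmetry is dropped.
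\end{abstract}

\maketitle

\section{Introduction}

\subsection{Assumptions on the spacetime}
We work with Lorentzian manifolds $(\M,g)$ of signature $(-,+,\dots,+)$ having the following properties.

\medskip\noindent
{\bf (A-1)} {\it $(\M,g)$ is a connected, time-oriented, globally hyperbolic $C^\infty$-manifold without boundary, of dimension $n\ge3$.}

\medskip\noindent
{\bf (A-2)} {\it A connected Lie group $\Gamma$ acts smoothly on $\M$ by isometries, and the action is proper on the open invariant set}
$$
\M_{tl}=\{X\in\M\,;\ K(X)\ \text{is timelike for some}\ K\in\mathfrak k\}.
$$
Here $\mathfrak k$ is the Lie algebra of $\Gamma$, whose elements are regarded as Killing fields.

\medskip
Our main examples satisfy in addition

\medskip\noindent
{\bf (A-3)} {\it $\Gamma=\R\times(S^1)^k$, the action is effective, and $\M_{tl}=\M$.}

\medskip
In this case the generator of the factor $\R$ is denoted by $T$. The set where $T$ is spacelike is the {\it ergoregion}, and its boundary is the {\it ergosphere}. Consider, for instance, the exterior of a stationary axisymmetric black hole or of a rotating star, written in the usual form
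\begin{equation}\label{circ}
g=-A^2dt^2+B^2(d\phi-\omega\,dt)^2+g',\qquad A>0 .
\end{equation}
Here $A,B,\omega$ and the Riemannian metric $g'$ depend only on the remaining two coordinates. For each point $X$, the Killing field $\p_t+\omega(X)\p_\phi$ is timelike at $X$, so that (A-3) holds. The Kerr exterior $r>r_+$ is of this form.

Let $P=-\mathrm{div}_g\nabla$ be the wave operator, and $G^+$, $G^-$ its retarded and advanced Green's operators. The measurements in an open set $U\subset\M$ are described by the {\it source-to-solution map}
$$
L_Uf=(G^+f)\big|_U,\qquad f\in C_0^\infty(U).
$$

\subsection{Inverse problems outside the ergoregion}
Static metrics are recovered by the boundary control method of Belishev \cite{Be} and Belishev--Kurylev \cite{BK}, which rests on Tataru's unique continuation theorem \cite{Ta}; see \cite{KKL}. Eskin \cite{E1} extended the method to time-independent Lorentzian metrics, and showed that boundary measurements determine the metric outside the ergoregion. At the ergosphere his procedure stops, since beyond it the energy is indefinite and Tataru's theorem cannot be applied with the field $T$. Whether one can continue to the event horizon was posed as an open problem in \cite[\S3]{E2} and \cite[\S6]{E3}. In two space dimensions the horizon has been recovered when the ergosphere is non-characteristic, see \cite{EH,E4}. In three or more space dimensions, the problem has to our knowledge remained open for smooth metrics, also in the axisymmetric class.

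Other uniqueness theorems require further structure. For metrics analytic in time, \cite{E5} assumes the geometric control condition, which is violated by the trapped light rays around a black hole. Curvature conditions are assumed in \cite{AFO}, and the parameters of Kerr--Newman--de Sitter metrics are found by separation of variables in \cite{DN}. See \cite{ORS} and \cite{OS} for recent positive and negative results on the Lorentzian Calder\'on problem. For nonlinear equations much more is known \cite{KLU}, but the method there uses the interaction of waves.

\subsection{Main result}
Let $U^{(i)}\subset\M^{(i)}$, $i=1,2$, be non-empty open sets. We say that {\it the data coincide under} $\psi$, if $\psi:U^{(1)}\to U^{(2)}$ is an isometry preserving the time orientation, and $L_{U^{(1)}}\psi^*=\psi^*L_{U^{(2)}}$.

\begin{theorem}\label{thmA}
Let $\M^{(1)},\M^{(2)}$ satisfy (A-1) and (A-2) with the same group $\Gamma$. Let $U^{(i)}\subset\M^{(i)}_{tl}$ be connected, open and $\Gamma$-invariant, and let $\M_0^{(i)}$ be the component of $\M^{(i)}_{tl}$ containing $U^{(i)}$. Assume that the data coincide under a $\Gamma$-equivariant map $\psi:U^{(1)}\to U^{(2)}$. Then $\psi$ extends to a $\Gamma$-equivariant isometry
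$$
\Phi:\M_0^{(1)}\to\M_0^{(2)},
$$
and the data on $\M_0^{(1)}$, $\M_0^{(2)}$ coincide under $\Phi$.
\end{theorem}

For $\Gamma=\R$ this is the recovery up to the ergosphere. With a larger group one passes through the ergosphere, and a single stationary observer is enough.

\begin{theorem}\label{thmB}
Let $\M^{(1)},\M^{(2)}$ satisfy (A-1), (A-2) and (A-3). Let $U^{(i)}$ be a connected open set, invariant under the flow of $T^{(i)}$, on which $T^{(i)}$ is timelike. Assume that the data coincide under a map $\psi$ such that $\psi_*T^{(1)}=T^{(2)}$ and $\psi_*\mathfrak k^{(1)}=\mathfrak k^{(2)}$ on $U^{(2)}$. Then $\psi$ extends to an isometry of $\M^{(1)}$ onto $\M^{(2)}$.
\end{theorem}

In particular, a globally hyperbolic black hole exterior (\ref{circ}) is determined all the way to the horizon. Neither analyticity nor the Einstein equations are used. The next theorem shows that stationarity alone is not sufficient. Thus the set $\M_0$ in Theorem \ref{thmA} cannot in general be replaced by the set of all points that exchange signals with $U$.

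\begin{theorem}\label{thmC}
There exists a metric $g_0$ on $\M=\R_t\times\R^3_x$ satisfying (A-1), (A-2), (A-3), with $T=\p_t$, which is Minkowskian in $U=\{|x|>R_0\}$ and has the following property. Every $C^\infty$-neighborhood of $g_0$ contains two globally hyperbolic, $t$-independent metrics $g$, $\widetilde g$ such that

\noindent
(1) $g=\widetilde g=g_0$ outside the ergoregion, and $I^+(U)=I^-(U)=\M$ for both metrics;

\noindent
(2) $g$ and $\widetilde g$ have the same map $L_U$;

\noindent
(3) no isometry $(\M,g)\to(\M,\widetilde g)$ is equal to the identity on $U$.
\end{theorem}

\begin{remark}
Suppose that two spacetimes agree outside a timelike cylinder and have the same Dirichlet-to-Neumann map on it. Gluing interior and exterior solutions shows that the maps $L_U$ coincide for exterior sets $U$. Hence Theorems \ref{thmA} and \ref{thmB} also apply to boundary data. We make no claim about axisymmetric metrics whose orbits cease to be timelike before the horizon is reached, beyond the recovery of $\M_0$.
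\end{remark}

The scheme of the proof is taken from Isozaki, Kurylev and Lassas \cite[\S5]{IKL}, who used it for surfaces with conical singularities; it has a precursor in \cite{LU}. One continues Green's functions into the part of the manifold already found, moves the sources and receivers there, and applies the boundary control method only in a small ball. The separate steps are glued together because Green's functions distinguish points, see also \cite{LLS}. Our observation is that such a scheme never needs a global energy. We may therefore {\it change the Killing field from one step to the next}, choosing one that is timelike at the point to be reached. Global hyperbolicity takes over the role of completeness.

The local step is an interior counterpart of the local step in \cite{E1}. We need it with a uniform radius, and give an independent proof based on the transfer of point sources. In \S2 we prepare unique continuation and controllability. The local step is carried out in \S3. Theorems \ref{thmA} and \ref{thmB} are proved in \S4, and Theorem \ref{thmC} in \S5.

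All functions are real-valued. We write $I^\pm(A)$ and $J^\pm(A)$ for the chronological and causal future and past of $A$, and $J(A)=J^+(A)\cup J^-(A)$. Distributions, in particular $\delta_X$, are paired with functions by means of the volume element $dV_g$. The flow of a field $K$ is denoted by $e^{sK}$. A {\it solution} always means a distribution $u$ with $Pu=0$.

\section{Waves on stationary spacetimes}

\subsection{Green's operators}
Put $E=G^+-G^-$. We use the following standard facts on globally hyperbolic manifolds, see \cite[Chap.~3]{BGP}, \cite[\S6]{DH} and \cite[Chaps.~8, 23, 26]{Ho}.

\medskip\noindent
{\bf (W-1)} $\supp G^\pm f\subset J^\pm(\supp f)$, and $G^-$ is the transpose of $G^+$. The operators $G^\pm$ commute with isometries preserving the time orientation. Their restrictions to a causally convex open set are the Green's operators of that set.

\medskip\noindent
{\bf (W-2)} The wave front set of a solution consists of null covectors and is invariant under the geodesic flow. $\WF(E\delta_X)$ is the set of all non-zero covectors cotangent to null geodesics through $X$. Away from $X$, $\WF(G^-\delta_X)$ is the part of this set lying over the past halves of these geodesics.

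\medskip\noindent
{\bf (W-3)} A solution $u$ is determined by its Cauchy data $(u,\p_\nu u)|_\Sigma$ on a smooth spacelike Cauchy hypersurface $\Sigma$. We have $u\in H^s_{loc}$ if and only if the data are in $H^s_{loc}\times H^{s-1}_{loc}$. Each covector in the wave front set of the data is the restriction to $T\Sigma$ of a covector in $\WF(u)$. The operator $E$ is continuous from $L^2_{comp}$ to the space of solutions with data in $H^1\times L^2$. If $X\in\Sigma$, the data of $E\delta_X$ are $(0,\delta_X)$.

\subsection{The model space}
Let $\eta$ be the Minkowski metric on $\R^n=\R_t\times\R^{n-1}_x$. We fix a sufficiently small $\e_0>0$. A {\it model metric} is a smooth metric $g$ on $\R^n$ which is independent of $t$, equals $\eta$ for $|x|\ge100$, and satisfies $\|g-\eta\|_{C^4}<\e_0$. The line $\{x=0\}$ is called the {\it axis}, and its points are written $q(s)=(s,0)$. For $X=(t,x)$ we put
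$$
\tau^+(X)=\min\{s\,;\,q(s)\in J^+(X)\},\qquad
\tau^-(X)=\max\{s\,;\,q(s)\in J^-(X)\},
$$
$$
\theta=\tfrac12(\tau^++\tau^-),\qquad \rho=\tfrac12(\tau^+-\tau^-).
$$
For $0<R\le3$, we define the diamond, its edge, and its open axial segment by
\begin{gather*}
D(s,R)=\{|\theta-s|+\rho<R\}=I^+(q(s-R))\cap I^-(q(s+R)),\\
S(s,R)=\{\theta=s,\ \rho=R\},\qquad \ell(s,R)=\{q(t)\,;\,|t-s|<R\}.
\end{gather*}

\begin{lemma}\label{geom}
(1) $\tau^\pm=t\pm|x|+O(\e_0|x|)$. For $0<|x|<10$ the functions $\tau^\pm$ are smooth, and $d\tau^\pm=dt\pm d|x|+O(\e_0)$ are null. Exactly two null geodesics through such a point $X$ meet the axis. They do so at $q(\tau^\pm(X))$, and they are cotangent to $d\tau^\pm$ at $X$. We denote their directions at the axis by $\omega^\pm(X)\in S^{n-2}$.

\noindent
(2) Each of the two maps $(\theta,\rho,\omega^\pm)$ is a diffeomorphism from $\{0<\rho<5\}$ onto $\R\times(0,5)\times S^{n-2}$.

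\noindent
(3) $S(s,R)$ lies on a smooth spacelike Cauchy hypersurface $\Sigma$ such that
$$
\Sigma\cap\big(J^+(q(s-R))\cup J^-(q(s+R))\big)\subset D(s,R)\cup S(s,R).
$$
\end{lemma}

\noindent{\bf Proof.}
Write $g$ as a positive multiple of $-(dt+b)^2+h$, where the 1-form $b$ and the Riemannian metric $h$ depend only on $x$. By Fermat's principle, null geodesics project to geodesics of the Finsler metric $F(\dot x)=|\dot x|_h-b(\dot x)$, with $t$ as arc length, and
$$
\tau^+=t+d_F(x,0),\qquad \tau^-=t-d_F(0,x).
$$
Now $F$ is a small compactly supported perturbation of the Euclidean norm. Hence its forward and backward geodesic polar coordinates at $0$ are globally defined, and $C^1$-close to the Euclidean ones on $|x|<10$. This gives (1). Along the rays of either coordinate system the derivative of $\rho$ is $1+O(\e_0)$, whence (2).

The function $t-\theta$ depends only on $x$, is $O(\e_0|x|)$, and has gradient $O(\e_0)$. Take $\kappa\in C_0^\infty((1/4,3))$ with $\kappa=1$ on $[1/2,2]$, and let $\Sigma$ be the graph of the function $s+\kappa(|x|/R)(t-\theta)$ of $x$. It is a spacelike Cauchy hypersurface. Its part $|x|<R/2$ lies in $D(s,R)$, and its part $|x|>2R$ misses both cones. On the remaining part $\theta=s$, so that a point lies in one of the cones exactly when $\rho\le R$. \qed

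\medskip
These models describe any spacetime near a timelike Killing orbit.

\begin{lemma}\label{model}
Let $\M$ satisfy (A-1) and (A-2), and let $K\in\mathfrak k$ be future timelike at $p$, with $\lambda=-g(K,K)(p)$. Let $O$ be a neighborhood of $p$. If $\e>0$ is small, and then $y$ is close enough to $p$, there exist a model metric $\widehat g$ and a diffeomorphism $\iota$ from $D(0,3)$ onto a causally convex open subset of $\M$ contained in $O$, such that
$$
\iota(q(t))=e^{\e tK}y,\qquad \iota_*\p_t=\e K,\qquad \iota^*g=\e^2\lambda\,\widehat g,\qquad p\in\iota(D(0,1)).
$$
\end{lemma}

\noindent{\bf Proof.}
Choose coordinates near $p$ in which $K=\p_t$ and $g(p)=\lambda\eta$. Move the origin to $y$, dilate by $\e^{-1}$, and divide the metric by $\e^2\lambda$. The result tends to $\eta$ in $C^4(|x|\le100)$ as $\e\to0$ and $y\to p$. Cutting off its difference from $\eta$ in $50\le|x|\le100$, we obtain $\widehat g$. By strong causality, a causal curve of $\M$ with end points close to $p$ stays in the coordinate patch. There $t$ is monotone along the curve and the coordinate speed is at most $2$. A causal curve joining two points of $\iota(D(0,3))$ therefore stays in $|x|<50$, and so in $\iota(D(0,3))$. \qed

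\subsection{Unique continuation}
We recall the theorem of Tataru \cite{Ta}, see also \cite{Ho2,RZ}.

\begin{theorem}\label{tataru}
Let $g$ be smooth and independent of $t$, with $\p_t$ timelike. If a smooth solution vanishes on one side of a smooth timelike hypersurface near a point $X$ of that hypersurface, it vanishes near $X$.
\end{theorem}

The pseudoconvexity condition in these references concerns only the covectors annihilating $\p_t$. It is void here, because the real quadratic symbol of $P$ is definite on these covectors and the hypersurface is non-characteristic.

\begin{lemma}\label{diamond}
Let $g$ be a model metric. A solution in $D(s,R)$ which vanishes near $\ell(s,R)$ vanishes in $D(s,R)$.
\end{lemma}

\noindent{\bf Proof.}
Since $\p_t$ is elliptic on the null cone, convolution in $t$ with a test function makes a solution smooth. Decreasing $R$ slightly, we may thus assume that the solution $u$ is smooth. Suppose $X_0\in\supp u$. Choose $R'<R$ and a smooth function $\varphi$ on $[-R',R']$, positive in the interior and zero at the end points, with $|\varphi'|<1$, such that $X_0$ belongs to $C_1$, where
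$$
C_\mu=\{|\theta-s|\le R',\ \rho\le\mu\varphi(\theta-s)\},\qquad 0\le\mu\le1.
$$
These sets are compact in $D(s,R)$, and $C_0$ misses $\supp u$. Let $\mu>0$ be the first value for which $C_\mu$ meets $\supp u$, and let $X$ be a common point. Then $\rho(X)>0$, and near $X$ the solution vanishes on one side of the hypersurface $\rho=\mu\varphi(\theta-s)$. Its conormal is
$$
\tfrac12(1-\mu\varphi')\,d\tau^+-\tfrac12(1+\mu\varphi')\,d\tau^-.
$$
This covector is spacelike, since $d\tau^\pm$ are null and $g^{-1}(d\tau^+,d\tau^-)<0$. This contradicts Theorem \ref{tataru}. \qed

\begin{lemma}\label{invUC}
Let $\M$ satisfy (A-1) and (A-2), and let $\Omega\subset\M_{tl}$ be connected, open and invariant. A solution $w$ in $\Omega$ which vanishes on a non-empty invariant open subset vanishes in $\Omega$.
\end{lemma}

\noindent{\bf Proof.}
Let $Z$ be the largest invariant open subset on which $w=0$, and let $p\in\Omega\cap\overline Z$. Apply Lemma \ref{model} with $O=\Omega$ and $y\in Z$. For every $\gamma\in\Gamma$, the solution $\gamma^*w$ vanishes on $Z$, which is a neighborhood of the orbit of $y$. By Lemma \ref{diamond} it vanishes on $\iota(D(0,3))$. This set does not depend on $\gamma$, so that $p\in Z$. Thus $Z$ is open and closed in $\Omega$. \qed

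\subsection{Approximate controllability}
For a solution $u$ in the model space, let $\|u\|$ be the $H^1\times L^2$-norm of its Cauchy data on $\{t=0\}$.

\begin{lemma}\label{control}
Let $g$ be a model metric, and $N$ an open neighborhood of $\ell(s,R)$.

\noindent
(1) If $h\in L^2$ has compact support in $D(s,R)$, there exist $f_j\in C_0^\infty(N)$ such that $\|Ef_j-Eh\|\to0$.

\noindent
(2) Let $\Lambda$ be a distribution of order at most $2$ supported at a point $Y\in D(s,R)$. If $\langle\Lambda,Ef\rangle=0$ for all $f\in C_0^\infty(N)$, then $\Lambda$ is a multiple of $P\delta_Y$. In particular, $Ef(Y)\ne0$ for some such $f$.
\end{lemma}

\noindent{\bf Proof.}
(1) Every continuous linear functional of the Cauchy data has the form $u\mapsto\int_{t=0}(v\p_\nu u-u\p_\nu v)\,dS$, where $v$ is a solution with data in $L^2\times H^{-1}$. By Green's formula its value at $Eh$ is $\int hv\,dV_g$. If it annihilates all $Ef$, $f\in C_0^\infty(N)$, then $v=0$ in $N$. By Lemma \ref{diamond}, $v=0$ in $D(s,R)$, so the functional annihilates $Eh$. The Hahn--Banach theorem gives (1).

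(2) We have $E\Lambda=0$ in $N$, hence near $Y$. As $\supp E\Lambda\subset J(Y)$, the Cauchy data of $E\Lambda$ on the slice through $Y$ vanish. Thus $E\Lambda=0$, and $k=G^+\Lambda=G^-\Lambda$ is supported in $J^+(Y)\cap J^-(Y)=\{Y\}$. Since $Pk=\Lambda$ has order at most $2$, $k$ is a multiple of $\delta_Y$. \qed

\section{Local reconstruction}

This section is devoted to the following proposition.

\begin{prop}\label{local}
Let $g^{(1)},g^{(2)}$ be model metrics, and $N\subset D^{(1)}(0,3)$ an open neighborhood of $\ell(0,3)$. Let $\psi:N\to D^{(2)}(0,3)$ be an isometric embedding which fixes $\ell(0,3)$ pointwise and satisfies $\psi_*\p_t=\p_t$. Assume that
\begin{equation}\label{dataE}
E^{(1)}f=\psi^*E^{(2)}\psi_*f\quad\text{in }N,\qquad f\in C_0^\infty(N).
\end{equation}
Then there is an isometry $\chi:D^{(1)}(0,1)\to D^{(2)}(0,1)$ equal to $\psi$ near $\ell(0,1)$.
\end{prop}

The point is that the size of the reconstructed set does not depend on the thickness of $N$. In the proof we identify $N$ with $\psi(N)$. This also identifies the null directions along the axis, in a way independent of $t$.

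\subsection{Blagovestchenskii's identity}
For a model metric, and a function $u$ whose support is compact in each bounded time interval, put
$$
\mathcal E(u,t_0)=\int_{t=t_0}\Big(\p_tu\,\p_\nu u-\tfrac12g(\p_t,\nu)\,g^{-1}(du,du)\Big)dS,
$$
where $\nu$ is the future unit normal. Since $\p_t$ is Killing, the increment of $\mathcal E$ between two slices is the integral of $Pu\,\p_tu$. For solutions we therefore simply write $\mathcal E(u)$. Since $\p_t$ is timelike, Poincar\'e's inequality shows that $\mathcal E(u)$ is equivalent to $\|u\|^2$ when the Cauchy data are supported in a fixed ball.

\begin{lemma}\label{blago}
For $f\in C_0^\infty(\R^n)$, we have $\mathcal E(Ef)=\frac12\int f\,\p_tEf\,dV_g$.
\end{lemma}

\noindent{\bf Proof.}
At late times $Ef=G^+f$, whence $\mathcal E(Ef)=\int f\p_tG^+f\,dV_g$. The operator $\p_t$ is antisymmetric and commutes with $G^\pm$. By (W-1), it follows that $\int f\p_tG^-f\,dV_g=-\int f\p_tG^+f\,dV_g$. \qed

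\begin{cor}\label{transfer}
Let $|s|+R<3$, and let $N'$ be an open neighborhood of $\ell(s,R)$ which is relatively compact in $N$. If $h\in L^2$ has compact support in $D^{(1)}(s,R)$, there exists $v\in H^1_{loc}(\R^n)$ such that
$$
P^{(2)}v=0,\qquad v=E^{(1)}h\ \text{ in }N,\qquad \supp v\subset J^{(2)}(\overline{N'}).
$$
\end{cor}

\noindent{\bf Proof.}
By Lemma \ref{control}, $E^{(1)}f_j\to E^{(1)}h$ for some $f_j\in C_0^\infty(N')$. By (\ref{dataE}) and Lemma \ref{blago}, the solutions $E^{(1)}(f_j-f_l)$ and $E^{(2)}(f_j-f_l)$ have the same energy. Hence $E^{(2)}f_j$ converges in the norm $\|\cdot\|$, and so in $H^1_{loc}(\R^n)$. The limit has the required properties. \qed

\subsection{Transfer of point sources}
Let $m$ be the integer such that
\begin{equation}\label{m}
m-1\le\tfrac12(n-1)<m .
\end{equation}
Fix $X\in D^{(1)}(0,1)$ off the axis, and put
$$
s=\theta^{(1)}(X),\qquad R=\rho^{(1)}(X),\qquad q^\pm=q(s\pm R).
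$$

\begin{lemma}\label{point}
There exists $w\in H^{1-m}_{loc}(\R^n)$ such that $P^{(2)}w=0$, $w=E^{(1)}\delta_X$ in $N$, and
$$
\supp w\subset J^{(2),+}(q^-)\cup J^{(2),-}(q^+).
$$
\end{lemma}

\noindent{\bf Proof.}
By (W-3) and (\ref{m}), $u=E^{(1)}\delta_X$ belongs to $H^{1-m}_{loc}$. Let $\e>0$ be small, and note that $X\in D^{(1)}(s,R+\e)$. Let $\alpha(t)$ be $t_+^{m-1}/(m-1)!$ multiplied by a cut-off function which equals $1$ near $0$ and has very small support. Then $\delta(t)=\p_t^m\alpha+\beta$ with $\beta\in C_0^\infty(\R)$, and
$$
u=\p_t^mu_1+u_2,\qquad u_1=\alpha*u,\quad u_2=\beta*u,
$$
the convolutions being taken in $t$. Both $u_j$ are solutions, and $\p_t^mu_j\in H^{1-m}_{loc}$. As $\p_t$ is elliptic on the null cone, $u_j\in H^1_{loc}$.

Let $\zeta(t)$ be smooth and pass from $0$ to $1$ in a very short interval around the time coordinate of $X$. Then $u_j=E^{(1)}h_j$ with $h_j=[P^{(1)},\zeta]u_j\in L^2$. The support of $h_j$ is so close to $X$ that it lies in $D^{(1)}(s,R+\e)$. Apply Corollary \ref{transfer} to $h_1,h_2$, taking for $N'$ an open set $N_\e$ which shrinks to the segment $[q^-,q^+]$ as $\e\to0$. With the resulting solutions $v_1,v_2$, put $w_\e=\p_t^mv_1+v_2$. Then $w_\e\in H^{1-m}_{loc}$, $w_\e=u$ in $N$, and $\supp w_\e\subset J^{(2)}(\overline{N_\e})$.

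The difference of two such solutions vanishes in $N$, hence in $D^{(2)}(0,3)$ by Lemma \ref{diamond}. Its Cauchy data on $\{t=0\}$ are supported in $\{|x|\le2\}$, which lies in this diamond. So the difference is zero, and $w=w_\e$ is independent of $\e$. Letting $\e\to0$ gives the assertion on the support. \qed

\subsection{Recognition of points}
By Lemma \ref{geom} (2), there is a unique point $\chi(X)$ whose coordinates $(\theta,\rho,\omega^-)$ with respect to $g^{(2)}$ are those of $X$ with respect to $g^{(1)}$.

\begin{lemma}\label{recog}
The solution of Lemma \ref{point} is $w=c(X)E^{(2)}\delta_{\chi(X)}$ for some constant $c(X)\neq0$.
\end{lemma}

\noindent{\bf Proof.}
The segment $\ell(s,R)$ misses the closed set $J^{(1)}(X)$. Hence $w$ vanishes near $\ell(s,R)$, and so in $D^{(2)}(s,R)$. Take $\Sigma$ as in Lemma \ref{geom} (3) for $g^{(2)}$. By Lemma \ref{point}, the Cauchy data of $w$ on $\Sigma$ are supported in the edge $S=S^{(2)}(s,R)$, which is a hypersurface of $\Sigma$. Let $Y$ be a point in their support.

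If a distribution is supported in a hypersurface, its wave front set contains the conormals at all points of its support. Indeed, in local coordinates it is a finite sum $\sum v_j(y)\delta^{(j)}(r)$. After multiplication by a test function, its Fourier transform along the conormal ray is a polynomial, which cannot decay unless it is zero.

By (W-3), $\WF(w)$ therefore contains a null covector at $Y$ annihilating $T_YS$. Such a covector is a multiple of $d\tau^{(2),+}$ or of $d\tau^{(2),-}$. By (W-2), the singularity propagates to $q^+$ or to $q^-$, respectively. Near these points $w=E^{(1)}\delta_X$, whose wave front set over $q^\pm$ is the single line corresponding to $\omega^{(1),\pm}(X)$. Consequently
$$
\omega^{(2),+}(Y)=\omega^{(1),+}(X)\qquad\text{or}\qquad\omega^{(2),-}(Y)=\omega^{(1),-}(X).
$$
By Lemma \ref{geom} (2), at most two points $Y\in S$ have this property.

The Cauchy data are thus finite sums of derivatives of point masses, and they belong to $H^{1-m}\times H^{-m}$. By (\ref{m}), in dimension $n-1$ the space $H^{1-m}$ contains no non-zero distribution supported at a point, and $H^{-m}$ contains only the multiples of the point mass. Hence $w=\sum_jc_jE^{(2)}\delta_{Y_j}$ with $c_j\neq0$ and at most two terms. The sum is not empty, because $w$ is singular at $q^-$. The points $Y_j$ are not causally related, so near $Y_j$ only one term is non-zero. By (W-2), $\WF(w)$ contains {\it all} null covectors at $Y_j$, in particular $d\tau^{(2),-}(Y_j)$. Propagating this covector to $q^-$, we obtain $\omega^{(2),-}(Y_j)=\omega^{(1),-}(X)$, that is, $Y_j=\chi(X)$. \qed

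\medskip\noindent{\bf Proof of Proposition \ref{local}.}
Off the axis, $\chi$ is a diffeomorphism between the two diamonds. If $X$ is close to a point of $\ell(0,1)$, the two null geodesics from $X$ to the axis lie in $N$, where the metrics agree. Hence $\chi=\psi$ near $\ell(0,1)$, and $\chi$ extends to a diffeomorphism $D^{(1)}(0,1)\to D^{(2)}(0,1)$. Since $E^{(i)}$ is antisymmetric, Lemmas \ref{point} and \ref{recog} give
\begin{equation}\label{cchi}
E^{(1)}f(X)=c(X)\,(E^{(2)}f)(\chi(X)),\qquad f\in C_0^\infty(N).
\end{equation}
By Lemma \ref{control} (2), the last factor is non-zero for a suitable $f$. Thus $c$ is smooth off the axis, and $c=1$ near $\ell(0,1)$ by (\ref{dataE}). We extend $c$ by $1$ to the axis.

For fixed $X$, the functional $u\mapsto P^{(1)}(c\,\chi^*u)(X)$ is a distribution of order at most $2$ supported at $\chi(X)$. By (\ref{cchi}) it annihilates all $E^{(2)}f$, $f\in C_0^\infty(N)$. By Lemma \ref{control} (2), there is a number $a(X)$ such that
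$$
P^{(1)}(c\,\chi^*u)=a\,\chi^*P^{(2)}u\qquad\text{for all smooth }u.
$$
Taking $u=1$, we find $P^{(1)}c=0$. Lemma \ref{diamond}, applied to $c-1$, gives $c=1$. A comparison of the principal symbols now shows that $\chi^*g^{(2)}=a\,g^{(1)}$. In particular $a$ is smooth and nowhere zero, and $a=1$ near the axis. Finally, for any metric $g$,
$$
aP_{ag}u=P_gu-\tfrac{n-2}{2}\,g^{-1}(d\log a,du).
$$
Since $n\ge3$, we get $da=0$, and $\chi$ is an isometry. \qed

\section{Uniqueness of the inverse problem}

In \S4.1 and \S4.2 we work under the assumptions of Theorem \ref{thmA}. Take a small coordinate ball $B$ with compact closure in $U^{(1)}$, and put $V^{(1)}=\Gamma\cdot B$, $V^{(2)}=\psi(V^{(1)})$. These sets are open, connected and invariant. Since the action is proper, the closure of $V^{(i)}$ in $\M^{(i)}_{tl}$ is contained in $U^{(i)}$.

\subsection{Identification of points by Green's functions}
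In the next lemma we omit the superscript $(i)$. The proof uses the light cone seen from $V$, in the spirit of \cite{KLU}.

\begin{lemma}\label{separate}
Let $X,X'\in\M_0$. If $G^+f(X)=G^+f(X')$ for all $f\in C_0^\infty(V)$, then $X=X'$.
\end{lemma}

\noindent{\bf Proof.}
The boundary of $I^\pm(V)$ is invariant and achronal. It contains no point of $\M_{tl}$, for otherwise it would contain a timelike Killing orbit. As $\M_0$ is connected, $\M_0\subset I^+(V)\cap I^-(V)$. Hence the connected set $V$ meets both $I^-(X)$ and $I^+(X)$, and therefore meets $\p J^-(X)$. Choose $Y\in V\cap\p J^-(X)$ different from $X$ and $X'$. It is joined to $X$ by a null geodesic $\gamma$.

Let $\gamma'\neq\gamma$ be a null geodesic through $X$ so close to $\gamma$ that it also enters $V$ near $Y$. By assumption $G^-\delta_X=G^-\delta_{X'}$ in $V$. By (W-2), both $\gamma$ and $\gamma'$, followed to the future from near $Y$, pass through $X'$. Suppose that they reach $X'$ before $X$. Going from $Y$ to $X'$ along $\gamma$, and then to $X$ along $\gamma'$, we obtain a broken null geodesic. This implies $Y\in I^-(X)$, which is false. Therefore $X'\in J^+(X)$. By symmetry $X\in J^+(X')$, and so $X=X'$. \qed

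\medskip
Following \cite{IKL}, we call a triple $(W^{(1)},W^{(2)},\Phi)$ {\it admissible} if $W^{(i)}\subset\M_0^{(i)}$ are open, $\Phi:W^{(1)}\to W^{(2)}$ is an isometry, and
\begin{equation}\label{adm}
G^{(1),\pm}f=\Phi^*G^{(2),\pm}\psi_*f\quad\text{in }W^{(1)},\qquad f\in C_0^\infty(V^{(1)}).
\end{equation}
The triple $(U^{(1)},U^{(2)},\psi)$ is admissible. Indeed, the case $+$ is our assumption, and the case $-$ follows by transposition.

By Lemma \ref{separate}, the maps of any two admissible triples agree where both are defined, and so do their inverses. The union of all admissible triples is therefore admissible. We denote its map by $\Phi$. If $(W^{(1)},W^{(2)},\Phi)$ is admissible, so is $(\gamma W^{(1)},\gamma W^{(2)},\gamma\Phi\gamma^{-1})$ for every $\gamma\in\Gamma$. Hence the domain of $\Phi$ is invariant, and $\Phi$ is equivariant. Let $\Omega^{(1)}$ be the component of this domain containing $U^{(1)}$, and $\Omega^{(2)}=\Phi(\Omega^{(1)})$. These sets are invariant, and $\Phi$ preserves the time orientation on $\Omega^{(1)}$.

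\subsection{Continuation by Green's functions}

\begin{lemma}\label{green}
If $h\in C_0^\infty(\Omega^{(1)})$, then $G^{(1),\pm}h=\Phi^*G^{(2),\pm}\Phi_*h$ in $\Omega^{(1)}$.
\end{lemma}

\noindent{\bf Proof.}
The difference $w$ of the two sides is a solution in $\Omega^{(1)}$. For $f\in C_0^\infty(V^{(1)})$, (W-1) and (\ref{adm}) give
$$
\int wf\,dV_{g^{(1)}}=\int h\,\big(G^{(1),\mp}f-\Phi^*G^{(2),\mp}\psi_*f\big)\,dV_{g^{(1)}}=0 .
$$
Thus $w=0$ in $V^{(1)}$, and Lemma \ref{invUC} applies. \qed

\begin{lemma}\label{maximal}
$\Omega^{(1)}=\M_0^{(1)}$.
\end{lemma}

\noindent{\bf Proof.}
Otherwise there is a smooth path $\mu:[0,1]\to\M_0^{(1)}$ with $\mu([0,1))\subset\Omega^{(1)}$ and $p=\mu(1)\notin\Omega^{(1)}$. Choose $K\in\mathfrak k$ which is future timelike at $p$. Shortening the path, we may assume that $K$ is future timelike along all of it.

We first find a point of $\M^{(2)}$ corresponding to $p$. Take $b>0$ so large that $bK\pm\dot\mu$ are future timelike along $\mu$. For $\sigma<1$, the two curves
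$$
[0,\sigma]\ni\sigma'\mapsto e^{\pm b(\sigma'-\sigma)K}\mu(\sigma')
$$
lie in $\Omega^{(1)}$, are timelike, and end at $\mu(\sigma)$. One is future directed and the other past directed. Applying $\Phi$, we see that
$$
\Phi(\mu(\sigma))\in J^+\big(e^{-bK}\Phi(\mu(0))\big)\cap J^-\big(e^{bK}\Phi(\mu(0))\big).
$$
This set is compact, since $\M^{(2)}$ is globally hyperbolic. Hence there are points $y_j\in\Omega^{(1)}$ such that $y_j\to p$ and $\Phi(y_j)\to p'\in\M^{(2)}$. By continuity, $K$ is future timelike at $p'$, and has the same length there as at $p$. In particular $p'\in\M_0^{(2)}$. Clearly $p\notin U^{(1)}$. Also $p'\notin U^{(2)}$, for otherwise $y_j=\psi^{-1}\Phi(y_j)$ would converge to a point of $U^{(1)}$. So $p$ and $p'$ have neighborhoods $O^{(i)}\subset\M_0^{(i)}$ disjoint from $V^{(i)}$.

We now apply Lemma \ref{model} at $p$ and at $p'$, with these neighborhoods, with the same small $\e$, and with the centers $y_j$ and $\Phi(y_j)$ for one large $j$. The constant $\e^2\lambda$ is the same for the two models. By (W-1), on the diamonds $D^{(i)}(0,3)$ the Green's operators of $\M^{(i)}$ are this constant times those of the models.

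The $K$-orbit of $y_j$ lies in $\Omega^{(1)}$, and $\Phi$ is equivariant. Read in the models, $\Phi$ is therefore an isometric embedding of a neighborhood of $\ell(0,3)$ which fixes the axis and preserves $\p_t$. By Lemma \ref{green}, it satisfies (\ref{dataE}). Proposition \ref{local} yields an isometry $\chi:W^{(1)}\to W^{(2)}$, where $W^{(i)}=\iota^{(i)}(D^{(i)}(0,1))$, which equals $\Phi$ near the axis.

For $f\in C_0^\infty(V^{(1)})$, the function $G^{(1),\pm}f-\chi^*G^{(2),\pm}\psi_*f$ is a solution in $W^{(1)}$, because $W^{(i)}\cap V^{(i)}=\emptyset$. It vanishes near the axis by (\ref{adm}), hence in $W^{(1)}$ by Lemma \ref{diamond}. Thus $(W^{(1)},W^{(2)},\chi)$ is admissible. The connected set $W^{(1)}$ contains $y_j$ and $p$, so that $p\in\Omega^{(1)}$. This is a contradiction. \qed

\medskip
The definition of admissibility is symmetric in the two spacetimes, so we also have $\Omega^{(2)}=\M_0^{(2)}$. Together with Lemma \ref{green}, this proves Theorem \ref{thmA}. \qed

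\subsection{Passing through the ergosphere}
We prove Theorem \ref{thmB}. Let $\mathcal N^{(i)}$ be the component of $\{T^{(i)}\ \text{is timelike}\}$ containing $U^{(i)}$. Theorem \ref{thmA}, with the group $\R$ generated by $T^{(i)}$, extends $\psi$ to an isometry $\Psi:\mathcal N^{(1)}\to\mathcal N^{(2)}$ under which the data coincide. Since $\Gamma^{(i)}$ is abelian and connected, it leaves $\mathcal N^{(i)}$ invariant.

On a connected manifold, Killing fields and isometries are determined by their restrictions to any open set. Hence $\Psi_*\mathfrak k^{(1)}=\mathfrak k^{(2)}$ on all of $\mathcal N^{(2)}$, and conjugation by $\Psi$ defines an isomorphism $\Gamma^{(1)}\to\Gamma^{(2)}$. If we identify the groups in this way, $\Psi$ is equivariant. We apply Theorem \ref{thmA} a second time, with the full group and with $\mathcal N^{(i)}$ in place of $U^{(i)}$. By (A-3), now $\M_0^{(i)}=\M^{(i)}$. \qed

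\section{Non-uniqueness without axial symmetry}

In an ergoregion, the equation for $t$-independent waves is hyperbolic. We construct such a wave with compact support in space, and use it as a conformal factor. That a solution of the wave equation can serve as an invisible conformal factor is the hidden conformal invariance used in \cite{LO}. The construction of the wave adapts the method of Pli\'s \cite{Pl} and Miller \cite{Mi} for elliptic equations with H\"older coefficients. The use of null frequencies makes our coefficients smooth, as in the examples with potentials in \cite{Ku,Al}.

\subsection{A stationary wave with compact support}
Let $(y,z)$ be coordinates on $\mathbb T^2=(\R/2\pi\Z)^2$, and let $\nabla'$ be the gradient in $(y,z)$.

\begin{lemma}\label{miller}
There exist a smooth function $u\not\equiv0$ and a smooth symmetric $2\times2$ matrix $b$ on $\R_r\times\mathbb T^2$, both supported in $|r|\le1$ and arbitrarily small in $C^\infty$, such that
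\begin{equation}\label{red}
(\p_r^2-\p_y^2+\p_z^2)u+\nabla'\cdot(b\nabla'u)=0 .
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
For $|r|<1$ put $s=\tan(\pi r/2)$. Primes on functions denote derivatives in $r$. Let $\lambda$ be a large integer. For $k\in\Z$, put $N_k=\lambda^22^{|k|}$, and
$$
\vartheta_k=y+(-1)^kz,\qquad \p_k=\tfrac12\big(\p_y+(-1)^k\p_z\big).
$$
Then $\p_k\vartheta_j$ is $1$ or $0$ according as $k-j$ is even or odd, and $\p_y^2-\p_z^2$ annihilates every function of $\vartheta_k$. Take $\kappa\in C_0^\infty((-3/4,3/4))$ equal to $1$ on $[-2/3,2/3]$, and $\widetilde\kappa\in C_0^\infty((-1,1))$ equal to $1$ on $[-3/4,3/4]$. We put
$$
e_k=\exp\big(-(\lambda+s^2)(1+(s-k)^2)\big),\qquad a_k=\kappa(s-k)e_k,
$$
$$
u=\sum_{k\in\Z}a_k\cos(N_k\vartheta_k),\qquad
b_0=\sum_{k\in\Z}\widetilde\kappa(s-k)\frac{e_k''}{N_k^2e_k}\,\p_k\otimes\p_k .
$$
The $k$-th term of $b_0$ acts only on the $k$-th term of $u$, by parity or by disjointness of supports. Hence, with $b=b_0$, the left-hand side of (\ref{red}) is
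$$
\sum_kR_k\cos(N_k\vartheta_k),\qquad R_k=a_k''-\kappa(s-k)e_k'' .
$$
The function $R_k$ is supported in the two intervals $2/3\le\pm(s-k)\le3/4$, and all these intervals are disjoint.

Fix one of them, and let $j=k\pm1$ accordingly. On this interval,
$$
u=a_k\cos A+a_j\cos B,\qquad A=N_k\vartheta_k,\quad B=N_j\vartheta_j,\quad a_j=e_j,
$$
and
\begin{equation}\label{ratio}
e_k/e_j\le e^{-(\lambda+s^2)/3}.
\end{equation}
Put $\p_A=N_k^{-1}\p_k$, $\p_B=N_j^{-1}\p_j$, $\varpi=2R_k/a_j$, and define on this interval
\begin{align*}
b_{k,j}={}&\varpi\sin A\sin B\,(\p_A\otimes\p_B+\p_B\otimes\p_A)\\
&+\varpi\Big(\frac12\cos A\cos B-\frac{a_k}{a_j}\sin^2A\Big)\p_B\otimes\p_B .
\end{align*}
The extension of $b_{k,j}$ by zero is smooth. In $\nabla'\cdot(b_{k,j}\nabla'u)$ the two terms containing $a_k\sin^2A\cos B$ cancel, and there remains
$$
-\varpi a_j\cos A\,\big(\sin^2B+\tfrac12\cos2B\big)=-R_k\cos A .
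$$
Therefore (\ref{red}) holds in $|r|<1$ with $b=b_0+\sum_k(b_{k,k+1}+b_{k,k-1})$.

It remains to estimate derivatives. Recall that $d/dr=\frac\pi2(1+s^2)\,d/ds$. Since $\log e_k$ is affine in $\lambda$, the $C^l$-norm of the $k$-th term of $b_0$ is at most
$$
C_l\,\lambda^{-2}(1+|k|)^{C_l}4^{-|k|}.
$$
By (\ref{ratio}), the $C^l$-norms of $b_{k,k\pm1}$ are at most
$$
C_l\,(\lambda2^{|k|})^{C_l}\exp\big(-(\lambda+(|k|-1)^2-1)/3\big),
$$
and the same bound holds for the $k$-th term of $u$. These bounds are summable in $k$, and their sums tend to $0$ as $\lambda\to\infty$. Hence $u$ and $b$ extend smoothly by zero to $|r|\ge1$, and are as small as we wish. At $r=0$ we have $u=e^{-\lambda}\cos(N_0\vartheta_0)$, so that $u\not\equiv0$. \qed

\subsection{Proof of Theorem \ref{thmC}}
Embed the shell $\mathcal S=[-2,2]\times\mathbb T^2$ in $\R^3$ as a neighborhood of a torus of revolution, in such a way that $\p_y$ is the rotation field about its axis. Take a rotation invariant Riemannian metric $h$ on $\R^3$ which equals $dr^2+dy^2+dz^2$ on $\mathcal S$ and is Euclidean for large $|x|$. Take also a rotation invariant $v\in C_0^\infty(\R^3)$ with $v=\sqrt2$ on $\mathcal S$. We define $g_0$ by
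$$
g_0^{-1}=-(\p_t+v\p_y)\otimes(\p_t+v\p_y)+h^{-1}.
$$
Causal curves have bounded coordinate speed, so the slices $t=\mathrm{const}$ are Cauchy hypersurfaces. The Killing field $\p_t+v(x)\p_y$, with $v(x)$ frozen, is timelike at $(t,x)$. Hence (A-1), (A-2), (A-3) hold. On $\R\times\mathcal S$ we have $g_0(\p_t,\p_t)=1$, so this set lies in the ergoregion. We choose $R_0$ so large that $g_0$ is Minkowskian in $U$.

In the coordinates $(t,r,y,z)$ we have $|\det g_0|=1$. With $u$ and $b$ from Lemma \ref{miller}, put $\sigma=g_0^{-1}+b$, and define $g$ on $\R\times\mathcal S$ by $g^{-1}=|\det\sigma|^{-1/2}\sigma$. Elsewhere we put $g=g_0$. Then $|\det g|^{1/2}g^{-1}=\sigma$, and for $t$-independent functions the equation $P_gu=0$ is exactly (\ref{red}). We set
$$
c=1+u,\qquad \widetilde g=c^2g .
$$
Both metrics are $t$-independent and arbitrarily close to $g_0$. They are globally hyperbolic for the same reason as $g_0$.

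The curves with velocity $\p_t+v\p_y+w$, $|w|_h\le1/2$, are timelike for both metrics. Up to a time-dependent rotation, such a curve can follow any prescribed path in $\R^3$. Hence every point is joined to $U$ by a future directed and by a past directed timelike curve. This proves (1).

Since $P_gc=0$, we have $P_{\widetilde g}\varphi=c^{-3}P_g(c\varphi)$ for all $\varphi$. The two metrics have the same causal structure, so that
$$
\widetilde G^+f=c^{-1}G^+(c^3f).
$$
As $c=1$ in $U$, this proves (2).

An isometry as in (3) would be a conformal transformation of $(\M,g)$ equal to the identity on an open set. In dimension at least $3$, a conformal transformation of a connected manifold is determined by its $2$-jet at one point \cite{Ko}. The isometry would thus be the identity, and then $c\equiv1$. This contradicts $u\not\equiv0$, and (3) follows. \qed

\end{document}
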